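\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=1in]{geometry}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\Sf}{\mathbb{S}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Free spheres need not be flat]{Free spheres need not be flat in dimensions at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $(n-1)$-sphere in $\Sf^n$ is free if it can be pushed into each complementary domain by continuous maps arbitrarily close to the inclusion. The free surface problem asks whether every free sphere is flat. We show that the answer is negative for every $n\geq 5$.

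Our sphere is wild exactly along a circle. One of its complementary domains is contractible and homologically bounded turning in all degrees, but not homotopically bounded turning. By duality, the homological condition is what allows us to recognize the space in which the sphere is built as $\Sf^n$.
\end{abstract}

\maketitle

\section{Introduction and main results}

A basic task of geometric topology is to tell a flat embedding from a wild one by looking at its complement. Recall that a topological $(n-1)$-sphere $S\subset\Sf^n$ is \emph{flat} if some homeomorphism of $\Sf^n$ takes it to the equator. An open set $U\subset\Sf^n$ is \emph{$1$-ULC} if for every $\varepsilon>0$ there is $\delta>0$ such that every loop in $U$ of diameter less than $\delta$ bounds a singular disk in $U$ of diameter less than $\varepsilon$. The standard criterion is due to Bing for $n=3$, and to \v{C}ernavski\u{\i} and Daverman for $n\geq 5$.

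\begin{proposition}[\cite{Bi61,Ce,Da73}]\label{prop:ulc}
Let $n=3$ or $n\geq 5$. An $(n-1)$-sphere in $\Sf^n$ is flat if and only if both of its complementary domains are $1$-ULC.
\end{proposition}

A flat sphere can be pushed off itself to either side, and several converses to this are known. Bing \cite{Bi59} proved that a $2$-sphere in $\Sf^3$ is flat if it can be pushed into each complementary domain by \emph{embeddings} arbitrarily close to the inclusion. Hempel \cite{He64} proved the same when it can be pushed into each side instantly by a \emph{homotopy}. Both hypotheses imply the following one. The sphere $S$ is \emph{free} if for each component $U$ of $\Sf^n\setminus S$ and each $\varepsilon>0$ there is a continuous map
\begin{equation}\label{eq:free}
g\colon S\to U\quad\text{with}\quad \dist(g(x),x)<\varepsilon\quad\text{for all }x\in S.
\end{equation}
The \emph{free surface problem} asks whether every free sphere is flat. It goes back to Hempel's work in dimension three \cite{He64,He69}. Free curves were studied by Gillman \cite{Gi}, and free and strongly free embeddings in higher dimensions by Bryant and Lacher \cite{BL}. We refer to \cite{BC,Da78,DV} for the surrounding theory. We know of no earlier answer to the problem in any dimension $n\geq3$.

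Our approach has a parallel in the theory of John domains. Goldstein, Grochulska, Guo, Koskela and Nandi \cite{GGGKN} used V\"ais\"al\"a's metric duality \cite{Va} to translate a local connectivity property of a domain into \emph{homological bounded turning} of its complement. They also showed, by a horned ball built with metric control, that a perfect fundamental group escapes this translation, so that \emph{homotopical bounded turning} may fail (see Section~\ref{sec:prelim} for the definitions). Our example shows the same contrast between homology and homotopy, and solves the free surface problem in all dimensions $n\geq5$.

\begin{theorem}\label{thm:sphere}
For every $n\geq 5$ there is a topological $n$-cell $V\subset\Sf^n$ such that the sphere $S=\partial V$ and the domain $U=\Sf^n\setminus V$ have the following properties:
\begin{enumerate}
\item $S$ is free;
\item the set of points at which $S$ is not locally flat is a circle $Z$;
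\item $U$ is contractible and, for some $\varphi$, homologically $(k,\varphi)$-bounded turning for all $k\geq0$;
\item $U$ is not homotopically $(1,\varphi)$-bounded turning for any $\varphi$.
\end{enumerate}
\end{theorem}

The circle $Z$ gives a negative answer to the corresponding question for curves.

\begin{theorem}\label{thm:circle}
For every $n\geq5$ there are a nowhere locally flat circle $Z\subset\Sf^n$ and maps $h_j\colon Z\times\Sf^{n-2}\to\Sf^n\setminus Z$ which converge uniformly to the projection onto $Z$, such that every $h_j(z,\cdot)$ has linking number $\pm1$ with $Z$.
\end{theorem}

Let us describe the construction. We start with the equator of $\Sf^n$ and insert on one side of it a sequence of tubes converging to a circle $Z$. The cross-section of each tube is a homology ball with a fixed perfect fundamental group $G$. The equator can still be pushed off itself, between the tubes, but the resulting space $X_0$ is not locally simply connected. We repair this by a degree one map $p\colon X_0\to X$ which fixes the equator. Freeness survives, since the maps in \eqref{eq:free} may be composed with $p$. Homological bounded turning survives because $p$ has degree one, and by duality it makes $X$ a cohomology manifold.

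The difficulty is to make $X$ locally simply connected without making the complementary domain $1$-ULC. Near every point of $Z$ we impose relations that put the group of each tube in the normal closure of the group of the next one. We take these relations in the kernel of a folding homomorphism $G*G\to G$, so that small loops remain essential. This kernel is a free group, so it has no nontrivial perfect subgroup that a plus construction in a single cross-section could kill. Instead we lay a long finite grope along $Z$: the relations at one position are products of commutators of the relations at the next position.

Several ingredients are classical. Gropes are due to \v{S}tan'ko and Cannon; see \cite{Ca}. The use of the complement of an acyclic complex as a contractible filling goes back to Newman \cite{Ne48}. Related constructions with acyclic decompositions and controlled plus constructions appear in \cite{DW,DT}. The passage from local homological connectivity of a domain to a generalized manifold is an idea of Wilder \cite{Wi}. We use $n\geq5$ both to embed the grope and to recognize $X$ as a manifold, and our results leave the cases $n=3,4$ open.

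\subsection*{Notation and structure}
Throughout, $n\geq5$ and $m=n-1$. Homology is singular, $H_c^*$ is Alexander--Spanier cohomology with compact supports, and the coefficients are $\Z$. We write $T=\R/8\Z$. For $J\subset T$ and $\eta>0$, the open $\eta$-neighborhood of $J$ is denoted by $J^\eta$. The letter $c$ stands for constants that depend only on $n$ and may change from line to line.

Section~\ref{sec:prelim} contains the definitions and the results we quote. The map that imposes the relations is built in Section~\ref{sec:plus}, and both theorems are proved in Section~\ref{sec:proof}. Two standard lemmas are proved in the appendix.

\section{Preliminaries and Definitions}\label{sec:prelim}

\subsubsection*{Bounded turning}
Let $\varphi\colon[0,\infty)\to[0,\infty)$ be continuous and increasing, with $\varphi(0)=0$ and $\varphi(r)\geq r$. Following \cite{GGGKN}, we call a domain $U$ \emph{homologically $(k,\varphi)$-bounded turning} if every reduced $k$-cycle in $U$ with support of diameter $r$ bounds a chain in $U$ with support of diameter at most $\varphi(r)$. We call it \emph{homotopically $(1,\varphi)$-bounded turning} if every loop in $U$ of diameter $r$ bounds a singular disk in $U$ of diameter at most $\varphi(r)$. The second condition implies that $U$ is $1$-ULC.

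An open subset $U$ of a compact metric space is \emph{locally acyclic} at $x\in\overline U$ if every neighborhood $O$ of $x$ contains a neighborhood $O'$ of $x$ such that $\widetilde H_*(U\cap O')\to\widetilde H_*(U\cap O)$ is zero. Suppose that $U$ is acyclic and locally acyclic at every point of $\overline U$. By a Lebesgue number argument, the diameter needed to fill the cycles of diameter at most $r$ tends to $0$ with $r$. Hence $U$ is homologically $(k,\varphi)$-bounded turning for all $k$, with a single $\varphi$.

\subsubsection*{Duality}
We need two consequences of Poincar\'e duality.

\begin{lemma}\label{lem:degree}
Let $p\colon U_0\to U$ be a proper map of degree one between connected oriented $n$-manifolds. Then $p_*\colon\widetilde H_*(p^{-1}(O))\to\widetilde H_*(O)$ is onto for every nonempty open $O\subset U$.
\end{lemma}

\begin{proof}
The restriction $p^{-1}(O)\to O$ is proper and takes the locally finite fundamental class $[p^{-1}(O)]$ to $[O]$. Every class in $H_*(O)$ has the form $u\frown[O]$ with $u\in H_c^*(O)$, and this equals $p_*(p^*u\frown[p^{-1}(O)])$. The reduced statement follows because $p_*$ preserves the augmentation.
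\end{proof}

We call $x\in X$ a \emph{cohomology $n$-manifold point} if the inverse system $H^k_c(O)$, indexed by the open neighborhoods $O$ of $x$, is pro-trivial for $k\neq n$ and pro-isomorphic to $\Z$ for $k=n$.

\begin{lemma}\label{lem:duality}
Let $V$ be a closed subset of a compact metric space $X$, and suppose that $U=X\setminus V$ is an oriented $n$-manifold. Let $x\in V\cap\overline U$ have a basis of open neighborhoods $O$ such that $O\cap V$ is homeomorphic to a closed half-space. If $U$ is locally acyclic at $x$, then $x$ is a cohomology $n$-manifold point.
\end{lemma}

\begin{proof}
For such $O$ we have $H^*_c(O\cap V)=0$. The exact sequence of the closed subset $O\cap V$ and Poincar\'e duality give natural isomorphisms
\[
H_c^k(O)\cong H_c^k(O\cap U)\cong H_{n-k}(O\cap U).
\]
The sets $O\cap U$ are nonempty, and their reduced homology is pro-trivial.
\end{proof}

\subsubsection*{Recognition of manifolds}
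A compact metric space $X$ is \emph{locally simply connected} if for every $\varepsilon>0$ all sufficiently small loops bound singular disks of diameter less than $\varepsilon$. It has the \emph{disjoint disks property} if any two maps of the $2$-disk into $X$ can be uniformly approximated by maps with disjoint images. We use the Edwards--Quinn recognition theorem in the following form.

\begin{proposition}\label{prop:recognition}
Let $n\geq5$, and let $X$ be a compact, connected, finite-dimensional metric space, some nonempty open subset of which is an $n$-manifold. Suppose that
\begin{enumerate}
\item every point of $X$ is a cohomology $n$-manifold point;
\item $X$ is locally simply connected;
\item $X$ has the disjoint disks property.
\end{enumerate}
Then $X$ is a closed topological $n$-manifold.
\end{proposition}

Indeed, by (1) the space $X$ is a cohomology manifold, and in particular it is cohomologically locally connected \cite[Chapter I]{Bo}. Together with (2) and finite dimensionality, the local Hurewicz theorem \cite{Hu} shows that $X$ is an ANR; compare \cite{DW}. So $X$ is an ENR homology $n$-manifold. Since it is connected and has a manifold point, it is a cell-like image of a manifold \cite{Qu}. By (3) and Edwards' theorem \cite{Ed,Da86} it is a manifold.

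\subsubsection*{The Poincar\'e sphere}
Let $\Delta$ be the Poincar\'e homology $3$-sphere with an open ball removed, and let $K\subset\inte\Delta$ be a $2$-dimensional spine. Then $K$ is acyclic, and $G=\pi_1(K)$ is a nontrivial perfect group with two generators $g_1,g_2$. Zeeman \cite{Ze} showed that $\Delta$ embeds in $\Sf^4$ with a product neighborhood, as a fiber of a twist-spun trefoil. Since $m\geq4$, the manifold
\[
C=\Delta\times D^{m-3}
\]
embeds piecewise linearly in $\R^m$. Its boundary is connected, so any boundary connected sum of two copies of $C$ also embeds in $\R^m$.

The $m$-manifold
\[
\partial(\Delta\times D^{m-2})=(\Delta\times\Sf^{m-3})\cup(\Sf^2\times D^{m-2})
\]
bounds an acyclic manifold, so it is a homology sphere. By van Kampen's theorem, the inclusion of each $K\times\{s\}$, $s\in\Sf^{m-3}$, induces an isomorphism of fundamental groups. Fix three of these copies of $K$ and remove an open ball away from them. We denote the result by $\Sigma$. Thus $\Sigma$ is acyclic, $\partial\Sigma=\Sf^{m-1}$, and $\pi_1(\Sigma)=G$. Each of the three copies of $K$ carries $\pi_1(\Sigma)$ and has regular neighborhood $C$.

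\section{A controlled plus construction}\label{sec:plus}

In this section $R\subset\R^m$ is a boundary connected sum of two copies of $C$. We write $\pi_1(R)=G'*G''$ for the corresponding free product. We are also given a homomorphism $\rho\colon\pi_1(R)\to G$ whose restrictions to $G'$ and $G''$ are isomorphisms. It defines a principal $G$-bundle over $R$, and we denote its pullback to $R\times T$ by $\xi$.

\begin{proposition}\label{prop:plus}
For every $0<\eta<1$ there are a compact connected oriented PL $n$-manifold $P$ with $\partial P=\partial R\times T$ and maps
\[
p\colon R\times T\to P,\qquad \tau\colon P\to T
\]
with the following properties.
\begin{itemize}
\item[(a)] On $\partial R\times T$ the map $p$ is the identity and $\tau$ is the projection. Moreover $p^{-1}(\partial P)=\partial R\times T$, the degree of $p$ is one, and $\dist(\tau p(x,t),t)<\eta$ for all $(x,t)$.
\item[(b)] Let $J\subset T$. Every path in $\tau^{-1}(J)$ with ends on $\partial P$ is homotopic in $\tau^{-1}(J^\eta)$, with fixed ends, to the $p$-image of a path in $R\times J^\eta$. The same holds for loops and free homotopies.
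\item[(c)] For every $t\in T$ there are two loops in $R\times\{t\}^\eta$ which, together with $G''$, normally generate $\pi_1(R)$, and whose $p$-images are null-homotopic in $\tau^{-1}(\{t\}^\eta)$.
\item[(d)] The $p$-image of every loop in $R\times\{0\}$ is null-homotopic in $P$.
\item[(e)] Let $I=T\setminus[-\eta,\eta]$. The restriction of $\xi$ to $\partial R\times I$ extends to a principal $G$-bundle over $\tau^{-1}(I)$.
\end{itemize}
\end{proposition}

Fix a large integer $\ell$ and put $\delta=8/\ell$ and $t_k=k\delta\in T$, so that $t_\ell=0$. All errors below are at most $c\delta$, and at the end we choose $\ell$ so that $c\delta<\eta$.

\subsubsection*{The grope}
Let $\Lambda$ be the free group on $x,y$, and let $\epsilon\colon\Lambda\to G$ send $x,y$ to $g_1,g_2$. Since $G$ is perfect, $\epsilon$ maps $[\Lambda,\Lambda]$ onto $G$. So there is an endomorphism $\theta$ of $\Lambda$ with
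\[
\theta(\Lambda)\subset[\Lambda,\Lambda],\qquad \epsilon\theta=\epsilon.
\]
Choose $a_i\in G'$ and $b_i\in G''$ with $\rho(a_i)=\rho(b_i)=g_i$, and define $\iota\colon\Lambda\to G'*G''$ by
\[
\iota(x)=a_1b_1^{-1},\qquad\iota(y)=a_2b_2^{-1}.
\]
Let $\kappa\colon G'*G''\to G$ be equal to $\rho$ on $G'$ and trivial on $G''$. Its kernel is the normal closure of $G''$. For every $i\geq0$,
\begin{equation}\label{eq:words}
\rho\,\iota\,\theta^i=1,\qquad \kappa\,\iota\,\theta^i=\epsilon.
\end{equation}

We build a finite $2$-dimensional polyhedron $\Gamma$. Start with the circle $T$, called the \emph{core}, with vertices $t_k$ and edges $e_k=[t_k,t_{k+1}]$. For $1\leq k<\ell$ attach two loops $x_k,y_k$ at $t_k$. At $t_\ell$ attach $K\vee K$ by its base point. Identify $\pi_1(K\vee K)$ with $G'*G''$, and let $x_\ell,y_\ell$ be edge loops in $K\vee K$ representing $\iota(x),\iota(y)$. Finally, for $1\leq k<\ell$ attach two $2$-cells \emph{over $e_k$}, along the words
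\begin{equation}\label{eq:cells}
x_k^{-1}\,e_k\,\theta(x)(x_{k+1},y_{k+1})\,e_k^{-1},\qquad
y_k^{-1}\,e_k\,\theta(y)(x_{k+1},y_{k+1})\,e_k^{-1}.
\end{equation}

Next we map $\Gamma$ to $\inte R\times T$. The first coordinate sends the core to a base point $q$, induces the chosen identification on $\pi_1(K\vee K)$, and sends $x_k,y_k$ to loops representing $\iota\theta^{\ell-k}(x)$ and $\iota\theta^{\ell-k}(y)$. It extends over the cells \eqref{eq:cells}, since their boundaries become trivial in $\pi_1(R)$. The second coordinate is the identity on the core, equals $t_k$ on what is attached at $t_k$, and maps the $2$-cells over $e_k$ into $e_k$.

Since $n\geq5$, a homotopy fixed on the core and moving points by less than $\delta$ turns this map into a PL embedding. From now on
\[
\{q\}\times T\subset\Gamma\subset\inte R\times T\subset\Sf^m\times T.
\]
Let $N\subset\inte R\times T$ be a regular neighborhood of $\Gamma$, taken in so fine a triangulation that the deformation retraction $N\to\Gamma$ and the retraction $N\setminus\Gamma\to\partial N$ move points by less than $\delta$. The boundary $\partial N$ is connected, because $N\setminus\Gamma$ is. Put
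\[
Y=(R\times T)\setminus\inte N,\qquad N^*=(\Sf^m\times T)\setminus\inte N.
\]
We say that a subset of either space lies \emph{over} $J\subset T$ if its projection to $T$ is contained in $J$.

\begin{lemma}\label{lem:contractible}
Let $\delta$ be small, and let $J\subset T$ be an open arc of length at most $1$. For $0\leq k\leq n$, every map $\Sf^k\to N^*$ with image over $J$ extends to a map $D^{k+1}\to N^*$ with image over $J^{c\delta}$.
\end{lemma}

\begin{proof}
For an open arc $J$ of length at most $2$ put
\[
\Omega(J)=(\Sf^m\times J)\setminus\Gamma,\qquad
\Gamma(J)=\Gamma\cap\big((\Sf^m\setminus\{q\})\times J\big).
\]
Then $\Omega(J)$ is the complement of the closed subpolyhedron $\Gamma(J)$ in $(\Sf^m\setminus\{q\})\times J\cong\R^n$. The codimension is at least $3$, so $\Omega(J)$ is connected and simply connected. Alexander duality gives
\begin{equation}\label{eq:alexander}
\widetilde H_i(\Omega(J))\cong H_c^{n-1-i}(\Gamma(J)),
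\end{equation}
naturally with respect to inclusions of arcs.

The words $\theta(x),\theta(y)$ have zero exponent sums. So the cellular boundaries of the cells \eqref{eq:cells} are $-x_k$ and $-y_k$. Consequently, the cellular cochain complex of $\Gamma$ relative to the core is a direct sum of acyclic complexes. There is one summand for each of the loops $x_k,y_k$ with $k<\ell$, spanned by that loop and its $2$-cell over $e_k$. The remaining summand is the reduced cochain complex of $K\vee K$.

For an arc $(t_a,t_b)$, with indices taken cyclically, let $\Gamma_{a,b}$ be the union of the open cells outside the core which are attached at some $t_k$ with $a<k<b$ or lie over some $e_k$ with $a\leq k<b$. Its complement is a subcomplex. Thus $\Gamma_{a,b}$ is open, and $H^*_c(\Gamma_{a,b})$ is computed by the cochains on its cells. Every summand involving a cell of $\Gamma_{a,b}$ has all its cells in $\Gamma_{a-1,b}$. Therefore
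\[
H_c^*(\Gamma_{a,b})\longrightarrow H_c^*(\Gamma_{a-1,b})
\]
is zero. We can choose $a,b$ so that
\[
\Gamma(J)\subset\Gamma_{a,b}\subset\Gamma_{a-1,b}\subset\Gamma(J^{c\delta}).
\]
By \eqref{eq:alexander}, the inclusion $\Omega(J)\to\Omega(J^{c\delta})$ is zero on reduced homology.

Now apply Lemma~\ref{lem:hurewicz} to a chain of such inclusions, whose length depends only on $n$. After increasing $c$, the inclusion $\Omega(J)\to\Omega(J^{c\delta})$ is zero on $\pi_k$ for all $k\leq n$. It remains to compose the resulting null-homotopies with the retraction $(\Sf^m\times T)\setminus\Gamma\to N^*$, which moves points by less than $\delta$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:plus}}]
Let $P=Y\cup_{\partial N}N^*$ be obtained by gluing disjoint copies of $Y$ and $N^*$, and let $\tau$ be the projection to $T$ on both parts. Since $\partial N$ is connected, the orientation of $Y$ extends to $P$.

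Define $p$ to be the identity on $Y$. To define it on $N$, triangulate $(N,\partial N)$ with mesh less than $\delta$. Send each vertex outside $\partial N$ to a point of $N^*$ with the same $T$-coordinate. Then extend over the simplices outside $\partial N$ by induction on their dimension, using Lemma~\ref{lem:contractible}. After $n$ steps we obtain a map $p\colon N\to N^*$ which is the identity on $\partial N$ and changes the $T$-coordinate by at most $c\delta$. The map $p$ is a homeomorphism over $Y\setminus\partial N$, so its degree is one. This proves (a).

For (b), we may assume that the path or loop consists of finitely many pieces, each lying in $Y$ or in $N^*$. The pieces in $Y$ are their own $p$-images. Every level $\Sf^m\times\{t\}$ meets $\partial N$. So by Lemma~\ref{lem:contractible} each point of $N^*$ can be joined to $\partial N$ by a path in $N^*$ over an arc of length $c\delta$. Subdividing and inserting such paths, we may assume that each piece $\beta$ in $N^*$ has its ends on $\partial N$ and lies over an arc of length $c\delta$. These ends can also be joined by a path $\gamma$ in $N$ over an arc of length $c\delta$: go to $\Gamma$, then to the core, and then along the core. Both $\beta$ and $p\gamma$ lie in $N^*$, and they have the same ends. By Lemma~\ref{lem:contractible} they are homotopic with fixed ends over an arc of length $c\delta$. This proves (b).

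For (c), take the loops $x_k,y_k\subset\Gamma$, where $1\leq k\leq\ell$ and $\dist(t_k,t)\leq\delta$. By \eqref{eq:words} their images under $\kappa$ are $g_1,g_2$, so together with $G''$ they normally generate $\pi_1(R)$. Their $p$-images lie in $N^*$ over $\{t\}^{c\delta}$, and Lemma~\ref{lem:contractible} applies. The same argument gives (d), since every loop in $R\times\{0\}$ is freely homotopic to a loop in $K\vee K\subset\Gamma$.

For (e), let $\Gamma'\subset\Gamma$ consist of the core arc $[t_1,t_{\ell-1}]$, the loops $x_k,y_k$ with $1\leq k\leq\ell-1$, and the $2$-cells over $e_1,\dots,e_{\ell-2}$. These loops generate $\pi_1(\Gamma')$, so $\xi$ is trivial over $\Gamma'$ by \eqref{eq:words}. If $c\delta<\eta$, the deformation retraction of $N$ carries $N\cap(R\times I)$ into $\Gamma'$. Hence $\xi$ is trivial over $\partial N\cap(R\times I)$. We can therefore glue $\xi$ over $Y\cap\tau^{-1}(I)$ to the trivial bundle over $N^*\cap\tau^{-1}(I)$.
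\end{proof}

\section{Proof of Theorems \ref{thm:sphere} and \ref{thm:circle}}\label{sec:proof}

\subsubsection*{Construction of $X_0$}
Let $V$ be the closed lower hemisphere of a standard $n$-sphere, let $S=\partial V$, and let $Z\subset S$ be a great circle, identified with $T$. Choose a standard bicollar $S\times(-1,1)$ with $V$ on the negative side, and a product neighborhood $\R^{m-1}\times T$ of $Z$ in $S$. Near $Z$ this gives coordinates $(u,t)\in\R^m\times T$ in which $V=\{u_m\leq0\}$ and $Z=\{u=0\}$. Write $z_t=(0,t)$.

For $j\geq1$ put $r_j=4^{-j}$. Let $B_j\subset\R^m$ be the closed ball of radius $r_j/8$ centered at $(0,\dots,0,r_j/2)$. Replace each $B_j$ by a copy $\Sigma_j$ of $\Sigma$, and denote by $M_j$ what becomes of the open ball $\{|u|<r_j\}$. The sets $M_j$ are taken as a neighborhood basis of the point $0\in M_1$.

Let $X_0$ be the compact metrizable space obtained from the $n$-sphere by replacing $\{|u|<r_1\}\times T$ with $M_1\times T$, and put $U_0=X_0\setminus V$. Then $X_0\setminus Z$ is an oriented PL manifold. Since $\Sigma$ is an acyclic manifold bounded by a sphere, the Mayer--Vietoris and van Kampen theorems give the following facts.
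\begin{itemize}
\item[(i)] The set $U_0$ is acyclic, and so is $U_0\cap(M_j\times J)$ for every open arc $J$.
\item[(ii)] The set $M_j\setminus\{0\}$ is connected, and its fundamental group is the free product of the groups $\pi_1(\Sigma_i)$, $i\geq j$.
\item[(iii)] Both $\pi_1(U_0)$ and $\pi_1(X_0\setminus Z)$ are normally generated by loops in the sets $\Sigma_i\times\{0\}$.
\end{itemize}
For (iii), note that removing the tubes $B_i\times T$ from the open upper hemisphere, or from the complement of $Z$, leaves a simply connected space, because their cores have codimension at least $3$.

The parallel spheres $S\times\{r_j\}$ miss all the tubes. So they define maps
\begin{equation}\label{eq:pushes}
f_j\colon S\to U_0,\qquad f_j(s)=(s,r_j),
\end{equation}
which converge uniformly to the inclusion $S\to X_0$.

\subsubsection*{Construction of $X$ and basic properties}
By (ii) there is a homomorphism $\rho\colon\pi_1(M_1\setminus\{0\})\to G$ which is an isomorphism on each free factor. Let $K_j,K_j',K_j''\subset\Sigma_j$ be the three copies of $K$. Join $K_j'$ to $K_{j+1}''$ by an arc in the upper half of $M_j\setminus\overline{M}_{j+2}$. By general position, these arcs can be chosen disjoint from one another and, except for their ends, from all the copies of $K$.

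Let $R_j$ be a thin regular neighborhood of the union of $K'_j$, $K''_{j+1}$ and the arc joining them. The sets $R_j$ are pairwise disjoint and miss every $K_i$, and $R_j$ lies in the upper half of $M_j\setminus\overline M_{j+2}$. Each $R_j$, with the homomorphism induced by $\rho$, is as in Section~\ref{sec:plus}. Here $G'$ is carried by $K_j'$ and $G''$ by $K''_{j+1}$.

Apply Proposition~\ref{prop:plus} with $\eta_j=2^{-j-2}$ to obtain $P_j$, $p_j$ and $\tau_j$. Let $X$ be the set obtained from $X_0$ by replacing each $R_j\times T$ with $P_j$. Then $X\setminus Z$ is an oriented PL $n$-manifold. Put $R_0=\emptyset$ and $A_j=M_j\setminus R_{j-1}$. This open set contains $M_{j+1}$ and every $R_i$ with $i\geq j$, and it misses every $R_i$ with $i<j$. For open $J\subset T$ define
\[
W_j(J)=\Big(\Big(A_j\setminus\bigcup_{i\geq j}R_i\Big)\times J\Big)\cup\bigcup_{i\geq j}\tau_i^{-1}(J)\subset X.
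\]
We take the sets $W_j(J)$ with $t\in J$ as a neighborhood basis of $z_t$.

The space $X$ is Hausdorff and second countable. It is compact, since every neighborhood of $Z$ contains some $W_j(T)$ and the complement of $W_j(T)$ is compact. Hence it is metrizable, and we fix a metric. It has dimension $n$ by the countable sum theorem. It contains the $n$-cell $V$ with its original topology, and we put $U=X\setminus V$.

Define $p\colon X_0\to X$ to be $p_j$ on $R_j\times T$ and the identity elsewhere. Proposition~\ref{prop:plus}(a) gives
\begin{equation}\label{eq:sandwich}
p^{-1}\big(W_{j+1}(J)\big)\subset M_{j+1}\times J^{\eta_j}\subset p^{-1}\big(W_j(J^{2\eta_j})\big),
\end{equation}
and the second inclusion holds for an arbitrary subset $J\subset T$. In particular $p$ is continuous at the points of $Z$. It is onto, because each $p_j$ has degree one, so $X$ is connected. Also $p^{-1}(V)=V$ and $p^{-1}(Z)=Z$. Thus $p\colon U_0\to U$ is a proper map of degree one.

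\begin{lemma}\label{lem:homology}
The domain $U$ is acyclic, and it is locally acyclic at every point of $\overline U$. Every point of $X$ is a cohomology $n$-manifold point.
\end{lemma}

\begin{proof}
Acyclicity follows from (i) and Lemma~\ref{lem:degree}. Let $J$ be an open arc of length at most $1$. By Lemma~\ref{lem:degree}, every class in $\widetilde H_*(U\cap W_{j+1}(J))$ is the $p$-image of a class in the preimage of this set. By \eqref{eq:sandwich} and (i), the latter class vanishes in $U_0\cap(M_{j+1}\times J^{\eta_j})$. Applying $p$, we see that
\[
\widetilde H_*\big(U\cap W_{j+1}(J)\big)\longrightarrow\widetilde H_*\big(U\cap W_j(J^{2\eta_j})\big)
\]
is zero. Hence $U$ is locally acyclic at the points of $Z$. Each $V\cap W_j(J)$ is homeomorphic to a closed half-space, so these are cohomology $n$-manifold points by Lemma~\ref{lem:duality}. Away from $Z$ the space $X$ is a manifold and $S$ is locally flat, and both local assertions are clear.
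\end{proof}

\subsubsection*{Small loops near $Z$}
A loop in $K_i\times\{t\}$ will be called an \emph{$(i,t)$-loop}. Such loops lie in both $U_0$ and $U$, and $p$ fixes them. Every loop in $\Sigma_i\times\{t\}$ is freely homotopic within that set to an $(i,t)$-loop.

\begin{lemma}\label{lem:loop}
For $i\geq2$, every $(i,t)$-loop bounds a singular disk in $W_{i-1}(\{t\}^{2\eta_{i-1}})$ whose image meets $Z$ at most in $z_t$.
\end{lemma}

\begin{proof}
Write $Q_i=W_{i-1}(\{t\}^{2\eta_{i-1}})$. These sets decrease and form a neighborhood basis of $z_t$.

We first work in $(M_i\setminus\{0\})\times\{t\}^{\eta_i}\subset X_0$. There the given loop is freely homotopic to a loop in $K_i'\times\{t\}\subset R_i\times\{t\}$. By Proposition~\ref{prop:plus}(c), this is a product of conjugates of loops in $K''_{i+1}\times\{t\}$ and of the two loops provided by (c) and their inverses. The loops in $K''_{i+1}\times\{t\}$ are freely homotopic to $(i+1,t)$-loops. We obtain a singular disk with finitely many holes. Apply $p$ to it, and fill the holes that correspond to the loops from (c) by their null-homotopies. By \eqref{eq:sandwich}, the result is a singular disk with holes in $Q_i\setminus Z$. Its outer boundary is the given loop, and its inner boundaries are $(i+1,t)$-loops.

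Repeat this in each hole, with $i+1$ in place of $i$, and continue inductively. Send every point that lies in a hole at all stages to $z_t$. A hole bounded by a $(k,t)$-loop is mapped into $Q_k$, and the closed holes of each stage lie in the interiors of those of the preceding stage. Hence the resulting map of the disk is continuous.
\end{proof}

\begin{lemma}\label{lem:small}
Let $J$ be an open arc of length at most $1$, let $t\in J$, and let $j\geq 1$.
\begin{enumerate}
\item Any two points of $W_{j+1}(J)\setminus Z$ can be joined by a path in $W_j(J^{2\eta_j})\setminus Z$.
\item Every loop in $W_{j+1}(J)\setminus Z$ bounds a singular disk in $W_j(J^{2\eta_j})$ whose image meets $Z$ at most in $z_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $E=(M_{j+1}\setminus\{0\})\times J^{\eta_j}$ is path connected. Since $p$ is onto, \eqref{eq:sandwich} gives
\[
W_{j+1}(J)\setminus Z\subset p(E)\subset W_j(J^{2\eta_j})\setminus Z.
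\]
This proves (1).

A loop as in (2) meets only finitely many $P_i$, all with $i\geq j+1$. Put it in general position with respect to their boundaries and apply Proposition~\ref{prop:plus}(b) to its pieces inside them. This shows that it is freely homotopic in $W_{j+1}(J^{\eta_j})\setminus Z$ to $p\gamma$ for some loop $\gamma$ in $E$. By (ii), $\gamma$ is a product in $E$ of conjugates of $(i,t)$-loops with $i\geq j+1$. Apply $p$ and fill these loops by Lemma~\ref{lem:loop}. All the fillings lie in $W_j(J^{2\eta_j})$.
\end{proof}

\begin{proposition}\label{prop:sphere}
The space $X$ is homeomorphic to $\Sf^n$, and $U$ is contractible.
\end{proposition}

\begin{proof}
Choose two disjoint dense subsets $Z_1,Z_2$ of $Z$. By Lemma~\ref{lem:small}, the fact that $X\setminus Z$ is a manifold, and compactness, the hypotheses of Lemma~\ref{lem:ddp} hold. So $X$ is locally simply connected and has the disjoint disks property. By Lemma~\ref{lem:homology} and Proposition~\ref{prop:recognition}, it is a closed $n$-manifold.

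Since $V$ is contractible,
\[
\widetilde H^k(X)\cong H^k_c(U)\cong H_{n-k}(U).
\]
As $U$ is acyclic, $X$ is a homology sphere.

By Proposition~\ref{prop:plus}(b) with $J=T$, every loop in $X\setminus Z$ is freely homotopic to the $p$-image of a loop in $X_0\setminus Z$. By (iii), the latter is a product of conjugates of loops in the sets $K_i'\times\{0\}$. Their $p$-images are null-homotopic in $P_i$ by Proposition~\ref{prop:plus}(d). So $X\setminus Z$ is simply connected. The same argument shows that $U$ is simply connected, and hence contractible.

By Lemma~\ref{lem:small}(1), every loop in the manifold $X$ can be approximated by a loop in $X\setminus Z$. Therefore $X$ is simply connected. It is thus a homotopy sphere, and it is homeomorphic to $\Sf^n$ by the topological Poincar\'e theorem in dimensions $n\geq5$ \cite{Ne66}.
\end{proof}

From now on we identify $X$ with $\Sf^n$. It remains to check that small loops have survived in the complement of $Z$.

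\begin{lemma}\label{lem:wild}
For $t\neq0$, the point $z_t$ has a neighborhood $W$ such that every neighborhood of $z_t$ contains a loop in $U$ which is not null-homotopic in $W\setminus Z$.
\end{lemma}

\begin{proof}
Choose an open arc $J\ni t$ and an index $j$ such that $J\cap[-\eta_j,\eta_j]=\emptyset$, and put $W=W_j(J)$. The homomorphism $\rho$ defines a principal $G$-bundle over $(A_j\setminus\{0\})\times J$. Restrict it to the complement of the sets $\inte R_i\times J$, $i\geq j$, and extend it over each $\tau_i^{-1}(J)$ by Proposition~\ref{prop:plus}(e). This gives a principal $G$-bundle over $W\setminus Z$, which is unchanged over $K_i\times\{t\}$ for $i\geq j$.

Since $\rho$ maps $\pi_1(K_i)$ isomorphically onto $G\neq1$, for each $i\geq j$ there is an $(i,t)$-loop with nontrivial holonomy. These loops are not null-homotopic in $W\setminus Z$. They lie in $U$ and converge to $z_t$ as $i\to\infty$.
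\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:sphere}}]
The components of $\Sf^n\setminus S$ are $\inte V$ and $U$. Since $V$ is a cell, $S$ can be pushed into $\inte V$ by maps arbitrarily close to the inclusion. With $f_j$ as in \eqref{eq:pushes}, the maps
\[
p\circ f_j\colon S\to U
\]
converge uniformly to $p|_S$, which is the inclusion. This proves (1).

The sphere $S$ is locally flat outside $Z$, because nothing was changed near those points. At a point of local flatness, sufficiently small loops in $U$ contract in arbitrarily small subsets of $U$. So by Lemma~\ref{lem:wild}, $S$ is not locally flat at any $z_t$ with $t\neq0$. The set of points where local flatness fails is closed, and (2) follows.

Property (3) follows from Proposition~\ref{prop:sphere}, Lemma~\ref{lem:homology} and the observation on bounded turning in Section~\ref{sec:prelim}. Finally, Lemma~\ref{lem:wild} shows that $U$ is not $1$-ULC, which gives (4).
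\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:circle}}]
The circle $Z$ has codimension at least $3$. If it were locally flat at a point, that point would have arbitrarily small neighborhoods $O$ with $O\setminus Z$ simply connected. Hence Lemma~\ref{lem:wild} shows, as above, that $Z$ is nowhere locally flat.

For $v\in\Sf^{m-1}=\Sf^{n-2}$ put $h_j(z_t,v)=p(r_jv,t)$. These maps avoid $Z$ and converge uniformly to the projection onto $Z$. In the hemisphere $V$, the circle $Z$ bounds the standard $2$-disk, which near $Z$ is the product of the negative $u_m$-axis with $T$. Since $p^{-1}(V)=V$ and $p$ is the identity on $V$, the map $h_j(z_t,\cdot)$ meets this disk transversally in exactly one point. Its linking number with $Z$ is therefore $\pm1$.
\end{proof}

\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
\section*{Appendix}

We include proofs of two standard facts in the form in which they were used. The first is a version of the eventual Hurewicz theorem.

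\begin{lemma}\label{lem:hurewicz}
For every $k\geq1$ there is an integer $\lambda(k)$ with the following property. If $E_0\to E_1\to\dots\to E_{\lambda(k)}$ are maps between simply connected CW complexes, each of them zero on reduced homology, then their composite factors through a $k$-connected CW complex.
\end{lemma}

\begin{proof}
Put $\lambda(1)=0$ and $\lambda(k+1)=2\lambda(k)+1$. In a chain of length $\lambda(k+1)$, the first $\lambda(k)$ maps factor by induction through a $k$-connected complex $E$, and the last $\lambda(k)$ maps through a $k$-connected complex $E'$. The resulting map $E\to E'$ passes through the middle map, so it is zero on $H_{k+1}$. By the Hurewicz theorem it is zero on $\pi_{k+1}$. Hence it extends over the $(k+1)$-connected complex obtained from $E$ by attaching $(k+2)$-cells that kill $\pi_{k+1}(E)$.
\end{proof}

\begin{lemma}\label{lem:ddp}
Let $Z$ be a closed nowhere dense subset of a compact metric space $X$, and suppose that $X\setminus Z$ is a PL manifold of dimension at least $5$. Let $Z_1,Z_2\subset Z$ be disjoint. Assume that for every $\varepsilon>0$ there is $\delta>0$ such that
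\begin{enumerate}
\item any two points of $X\setminus Z$ at distance less than $\delta$ are joined by a path in $X\setminus Z$ of diameter less than $\varepsilon$;
\item for $i=1,2$, every loop in $X\setminus Z$ of diameter less than $\delta$ bounds a singular disk in $(X\setminus Z)\cup Z_i$ of diameter less than $\varepsilon$.
\end{enumerate}
Then $X$ is locally simply connected and has the disjoint disks property.
\end{lemma}

\begin{proof}
Let $f\colon\partial D^2\to X$ be a loop of diameter less than $r$. Take a locally finite triangulation of $\inte D^2$ whose mesh tends to $0$ at the boundary. For each vertex $v$ choose a nearest point $v'\in\partial D^2$, and send $v$ to a point of $X\setminus Z$ within distance $r|v-v'|$ of $f(v')$. If $r$ is small, we can extend over the edges by (1) and then over the triangles by (2). For each simplex $\sigma$ we choose an extension whose diameter exceeds the infimum by at most $r\diam\sigma$. The diameters of the images of the simplices then tend to $0$ at the boundary, so we obtain a continuous extension of $f$. Its diameter tends to $0$ with $r$, uniformly in $f$. Hence $X$ is locally simply connected.

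Now let $f_1,f_2\colon D^2\to X$ be maps. Take a fine finite triangulation of $D^2$, move the images of the vertices slightly off $Z$, and extend by (1) and (2). This gives arbitrarily close approximations $f_i'$ of $f_i$ with images in $(X\setminus Z)\cup Z_i$. The intersection of the two images is a compact subset of $X\setminus Z$. Since $2+2<5$, an arbitrarily small general position adjustment near this set makes the images disjoint.
\end{proof}

\end{document}
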